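\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,geometry}
\setlist[enumerate,1]{label=(\roman*)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\B{\mathbb B}
\newcommand\E{\mathbb E}
\newcommand\M{\mathcal M}
\newcommand\D{\mathcal D}
\newcommand\loc{\mathrm{loc}}
\newcommand\dd{\,\mathrm d}
\DeclareMathOperator\var{Var}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dist{dist}

\title{Endpoint second order regularity of the centered maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every dimension the total variation of the Hessian of the centered Hardy-Littlewood maximal function is at most a dimensional constant times that of the Hessian of the function. On the line this answers a question of Weigt, who showed that the corresponding bound fails for the uncentered operator. We also prove the analogous inequality for the Laplacian.
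\end{abstract}

\section{Introduction}

\subsection{First derivative bounds}

For a locally integrable $f:\R^d\to\R$ put
\[
A_rf(x):=\fint_{B(x,r)}f(y)\dd y,\qquad
\M f:=\sup_{r>0}A_rf,\qquad Mf:=\M|f|.
\]
Thus $M$ is the centered Hardy-Littlewood maximal operator and $\M$ is its signed version. Their regularity theory begins with the following result of Kinnunen.

\begin{theorem}[\cite{Ki}]
If $1<p\le\infty$ and $f\in W^{1,p}(\R^d)$, then $\|\nabla Mf\|_{L^p}\le C_{d,p}\|\nabla f\|_{L^p}$.
\end{theorem}

The proof rests on the $L^p$ boundedness of $M$, and Haj\l asz and Onninen \cite{HO} asked what happens at $p=1$. On the line, the bound was proved for the uncentered operator by Tanaka \cite{Ta}, with the best constant due to Aldaz and P\'erez L\'azaro \cite{AP}. For the centered operator it was proved by Kurka when $d=1$, and recently by OpenAI when $d=2$ and by Long for all $d\ge2$.

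\begin{theorem}[\cite{Ku,OA,Lo}]
If $f\in W^{1,1}(\R^d)$, then $\|\nabla Mf\|_{L^1}\le C_d\|\nabla f\|_{L^1}$.
\end{theorem}

\subsection{Second derivative bounds}

Taking a supremum of smooth functions creates corners. Already on the line, this rules out $L^p$ bounds for the $k$th derivative of a maximal function when $k\ge3$, and when $k=2$ and $p>1$; see \cite{W,LMPW}. Beyond first order only $(k,p)=(2,1)$ is left, with the second derivative understood as a measure. For $d=1$ the inequality in question is
\begin{equation}\label{eq:question}
\var\bigl((\M f)'\bigr)\le C\var(f').
\end{equation}

Temur \cite{Te} proved a version of \eqref{eq:question} for characteristic functions and the uncentered maximal operator $M^{\mathrm u}_{\mathbb Z}$ on the integers. Liao, Madrid, Palsson and Weigt found its sharp form.

\begin{theorem}[\cite{LMPW}]\label{thm:LMPW}
If $S\subset\mathbb Z$ and $1\le p\le\infty$, then $\|(M^{\mathrm u}_{\mathbb Z}\chi_S)''\|_{\ell^p}\le\frac12\|\chi_S''\|_{\ell^p}$.
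\end{theorem}

For general functions, Weigt showed that the uncentered operator behaves differently.

\begin{theorem}[\cite{W}]
The uncentered analog of \eqref{eq:question} holds for even functions that are nonincreasing on $(0,\infty)$. It fails for every constant $C$ in the class of functions with one local maximum.
\end{theorem}

His counterexample perturbs a concave function. Concave functions are fixed by $\M$, so the construction does not apply to the centered operator. At the end of the introduction of \cite{W} he asks whether \eqref{eq:question} holds for the centered operator. To our knowledge this has been open even for symmetric decreasing functions, and no bound of this type has been known for $d\ge2$.

\subsection{Table of known results}

Table~\ref{table:old} records for which $(k,p)$ the $L^p$ bound on the $k$th derivative was known.

\begin{table}[h]
\centering
\begin{tabular}{|c|ccc|}
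\hline
 & $k=1$, $p>1$ & $k=1$, $p=1$ & $k=2$, $p=1$\\
\hline
uncentered, $d=1$ & holds & holds & fails\\
centered, $d=1$ & holds & holds & open\\
centered, $d\ge2$ & holds & holds & open\\
\hline
\end{tabular}
\caption{Known derivative bounds for general functions.}
\label{table:old}
\end{table}

\section{Main Results}

We settle both open entries of Table~\ref{table:old}. Write $D^2f$ for the distributional Hessian and $\|\cdot\|$ for the total variation norm, which is $\infty$ for a distribution that is not a finite measure. Matrices carry the Euclidean norm.

\begin{theorem}\label{thm:hessian}
Let $d\ge1$ and $f\in L^1_\loc(\R^d)$ with $\|D^2f\|<\infty$. Let $u$ be $\M f$ or $Mf$, and assume $u\not\equiv\infty$. Then $u\in L^1_\loc(\R^d)$ and
\[
\|D^2u\|\le C_d\|D^2f\|.
\]
\end{theorem}

In particular \eqref{eq:question} holds, and $\|D^2Mf\|\le C_d\|D^2f\|_{L^1}$ for all $f\in W^{2,1}(\R^d)$. The Laplacian satisfies an inequality of its own.

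\begin{theorem}\label{thm:laplacian}
Let $d\ge1$ and $f\in L^1_\loc(\R^d)$ with $\|\Delta f\|<\infty$. Let $u$ be $\M f$ or $Mf$, and assume $u\not\equiv\infty$. Then $u\in L^1_\loc(\R^d)$ and
\[
\|\Delta u\|\le C_d\|\Delta f\|.
\]
\end{theorem}

Both theorems follow from uniform bounds for the truncations $\M_{a,b}f:=\max_{a\le r\le b}A_rf$.

\begin{theorem}\label{thm:truncated}
For all $0<a<b<\infty$ and $f\in L^1_\loc(\R^d)$ we have
\[
\|\Delta\M_{a,b}f\|\le C_d\|\Delta f\|,\qquad \|D^2\M_{a,b}f\|\le C_d\|D^2f\|.
\]
\end{theorem}

\begin{remark}
For $d\ge2$ the quantities $\|\Delta f\|$ and $\|D^2f\|$ are not comparable, so neither of Theorems~\ref{thm:hessian} and~\ref{thm:laplacian} contains the other. We do not determine the best constants.
\end{remark}

\paragraph{Proof strategies}
\begin{enumerate}
\item We start from the idea behind Theorem~\ref{thm:LMPW}. There, the maximal function is convex away from $S$, so the sum of the absolute values of its second differences over a gap of $S$ telescopes. A reduction to one sign also appears in \cite{W}. We use this idea twice. In Lemma~\ref{lem:onesided} it reduces the theorems to a pointwise lower bound for the Hessian. In Lemma~\ref{lem:convex} we apply it to an auxiliary concave function, which makes up for the fact that $\M f$ need not be convex on $\{\M f>f\}$.
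\item The lower bound consists of a second moment of $\Delta f$ over the optimal ball, taken about a point that we may choose, and a trace free remainder. The moment is estimated by $\Delta f$ alone. On each dyadic cube we split $\Delta f$ into a part of one sign and pieces of mean zero. Lemma~\ref{lem:convex} handles the first part, and Lemma~\ref{lem:spheres} bounds the mass of the pieces that a sphere can meet.
\item The closest techniques are those of the first order theory in \cite{Lo}, which builds on \cite{OA}. Mean zero pieces weighted by their size, the vanishing radial moment at an optimal radius, kernels that vanish at a chosen point, and strip estimates for pairs of points all appear there. We do not use the results of these papers. We also borrow random dyadic grids from \cite{NTV} and the idea of following a heavy path in a tree from \cite{ST}. The concavity in Lemma~\ref{lem:convex} is a relative of the semiconcavity of the squared distance to a measure \cite{CCM}.
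\item The remainder matters only for the Hessian in dimension $d\ge2$. We estimate it by comparing $f$ with a harmonic function on the optimal ball.
\end{enumerate}

\section{Preliminaries}

All implicit constants depend only on $d$. We write $\B=B(0,1)$ and $z^{\otimes2}=z\otimes z$. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

\subsection{One-sided bounds}

Fix $\zeta\in C_c^\infty(B(0,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $\B$, and let $\zeta_L=\zeta(\cdot/L)$.

\begin{lemma}\label{lem:onesided}
Let $g\in L^1_\loc(\R^d)$ satisfy $\liminf_{L\to\infty}\int g\,\Delta\zeta_L\le\gamma$, and let $\sigma\ge0$ be a finite measure.
\begin{enumerate}
\item If $\Delta g\ge-\sigma$, then $\|\Delta g\|\le\gamma+2\|\sigma\|$.
\item If $D^2g\ge-\sigma I$, then $\|D^2g\|\le\gamma+2d\|\sigma\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the distribution $\Delta g+\sigma$ is a nonnegative measure. Testing against $\zeta_L$ shows that its mass is at most $\gamma+\|\sigma\|$. In (ii), $D^2g+\sigma I$ is a positive semidefinite measure. Its total variation is at most the mass of its trace $\Delta g+d\sigma$, and hence at most $\gamma+d\|\sigma\|$.
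\end{proof}

Let $\Gamma$ be the radial fundamental solution, $\Delta\Gamma=\delta_0$. For a bounded radial probability density $\phi$ supported in $\overline{B(0,r)}$, put $K_\phi=\Gamma*\phi-\Gamma$. By Newton's theorem, $K_\phi$ is integrable and vanishes outside $B(0,r)$, and
\begin{equation}\label{eq:newton}
\nabla K_\phi(y)=-\frac{y}{d|\B||y|^d}\int_{|z|>|y|}\phi(z)\dd z,\qquad \phi*f-f=K_\phi*\Delta f.
\end{equation}
We write $K_r$ when $\phi$ is the uniform density on $B(0,r)$. By \eqref{eq:newton}, $K_r$ is nonnegative and increases with $r$, and $|\nabla(K_r-K_1)|\lesssim1$ for $r\ge1$. We also fix a smooth radial probability density $\varphi$ supported in $B(0,1/4)$, and set $\varphi_r=r^{-d}\varphi(\cdot/r)$.

\begin{lemma}\label{lem:basic}
Let $f\in L^1_\loc(\R^d)$ with $\|\Delta f\|<\infty$.
\begin{enumerate}
\item We have $\M_{a,b}f-f\in L^1(\R^d)$.
\item If $\M f\not\equiv\infty$, then $\M f\in L^1_\loc(\R^d)$.
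\item If $Mf\not\equiv\infty$, then $\|\Delta|f|\|\lesssim\|\Delta f\|$ and $\|D^2|f|\|\lesssim\|D^2f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost everywhere, $\sup_{r\le b}|A_rf-f|\le K_b*|\Delta f|\in L^1$. This gives (i). The functions $A_rf-A_1f$ with $r\ge1$ are uniformly Lipschitz, so their supremum is Lipschitz once it is finite at one point. Together with the previous bound for $b=1$, this gives (ii).

If $Mf(x_0)<\infty$, then $|\nabla\varphi_r*f|\lesssim Mf(x_0)/r$ on $B(x_0,r)$. Use \eqref{eq:newton} with $\phi=\varphi_r$ and let $r\to\infty$. We get $f\in W^{1,1}_\loc$ and $|\nabla f|\lesssim|\cdot|^{1-d}*|\Delta f|$, so
\[
\Bigl|\int|f|\,\Delta\zeta_L\Bigr|\lesssim\frac1L\int_{B(0,2L)}|\nabla f|\lesssim\|\Delta f\|.
\]
We also have Kato's inequality $\Delta|f|\ge-|\Delta f|$ and, if $\|D^2f\|<\infty$, its analog $D^2|f|\ge-|D^2f|I$. For smooth $f$ these follow by differentiating $(f^2+\varepsilon)^{1/2}$, and in general by mollification. Now apply Lemma~\ref{lem:onesided}.
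\end{proof}

\subsection{Balanced balls}

From here until Section~\ref{sec:final} we fix $0<a<b$ and $f\in C^\infty(\R^d)$ with $\nu:=\Delta f\in L^1(\R^d)$.

\begin{definition}
The ball $B(x,r)$ is \emph{balanced} if $\int(r^2-|y-x|^2)_+\,\nu(y)\dd y=0$. For $e\in\R^d$ set
\[
T_e(x,r):=\fint_\B(z-e)^{\otimes2}\nu(x+rz)\dd z,\qquad T(x,r):=\inf_{e\in\R^d}|T_e(x,r)|,
\]
\[
W(x,r):=\fint_\B\bigl(D^2f(x+rz)-z^{\otimes2}\nu(x+rz)\bigr)\dd z.
\]
\end{definition}

Note that $\tr W(x,r)=0$ when $B(x,r)$ is balanced.

\begin{lemma}\label{lem:test}
Let $U(x,r)=A_rf(x)$ and suppose $\partial_rU(x,r)=0$. Then $B(x,r)$ is balanced. For every $e\in\R^d$, the Hessian of $x'\mapsto U(x',r-e\cdot(x'-x))$ at $x'=x$ equals $T_e(x,r)+W(x,r)$.
\end{lemma}

\begin{proof}
Below, $\nu$ and $\nabla f$ are evaluated at $x+rz$. Since $z=-\frac12\nabla(1-|z|^2)$, integration by parts gives
\[
\partial_rU=\fint_\B z\cdot\nabla f\dd z=\frac r2\fint_\B(1-|z|^2)\nu\dd z.
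\]
This proves the first claim. Differentiating the last expression and integrating by parts again,
\[
\nabla_x\partial_rU=\fint_\B z\,\nu\dd z,\qquad
\partial_r^2U=\fint_\B\nu\dd z-\frac{d+1}2\fint_\B(1-|z|^2)\nu\dd z.
\]
The last integral vanishes for a balanced ball. So the Hessian in question is
\[
\fint_\B\bigl(D^2f(x+rz)+(e\otimes e-e\otimes z-z\otimes e)\nu\bigr)\dd z=T_e+W.\qedhere
\]
\end{proof}

\subsection{A dyadic decomposition}

Choose $L=2^n\cdot4da\ge4db$ with $n\in\mathbb N$, and let $\omega$ be uniformly distributed in $\R^d/L\mathbb Z^d$. Let $\D$ consist of the cubes
\[
\omega+2^{-j}L\bigl(k+[0,1)^d\bigr),\qquad 0\le j\le n,\quad k\in\mathbb Z^d.
\]
We write $\ell(P)$, $c_P$ and $\ch(P)$ for the side length, the center and the set of children of $P\in\D$. The cubes with $j=n$ have no children and are called \emph{leaves}. Sums over cubes run over $\D$, the symbol $\subset$ allows equality, and $\E$ is the expectation in $\omega$.

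\begin{lemma}\label{lem:decomposition}
For each $P\in\D$ there are bounded functions $\mu_P,\nu_P$ vanishing outside $P$, such that $\mu_P$ does not change sign, $\int\nu_P=0$, and
\begin{equation}\label{eq:decomposition}
\nu\chi_Q=\mu_Q+\sum_{P\subset Q}\nu_P\qquad\text{for all }Q\in\D.
\end{equation}
The number $m_P:=\|\nu_P\|_{L^1}$ depends on the cube $P$ but not otherwise on $\omega$, and $\sum_Pm_P\le3\|\nu\|_{L^1}$.
\end{lemma}

\begin{proof}
For a leaf let $\mu_P=\chi_P\fint_P\nu$ and $\nu_P=\nu\chi_P-\mu_P$. The leaves contribute at most $2\|\nu\|_{L^1}$ to $\sum m_P$.

For any other cube let $g=\sum_{P'\in\ch(P)}\mu_{P'}$, so that inductively $\int g=\int_P\nu$. Let $\mu_P=\theta g_+$ if $\int g\ge0$ and $\mu_P=-\theta g_-$ otherwise, where $\theta\in[0,1]$ is chosen so that $\int\mu_P=\int g$. Put $\nu_P=g-\mu_P$. Then \eqref{eq:decomposition} holds by induction, and
\[
m_P=\sum_{P'\in\ch(P)}\Bigl|\int_{P'}\nu\Bigr|-\Bigl|\int_P\nu\Bigr|.
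\]
These terms telescope to at most $\|\nu\|_{L^1}$.
\end{proof}

We say that $B(x,r)$ \emph{fits} $Q\in\D$ if $B(x,r)\subset Q$ and $\ell(Q)\le8dr$. If $a\le r\le b$, then some generation has side length $\ell\in[4dr,8dr)$. The ball meets a face of a cube of this generation with probability at most $2dr/\ell$. Hence
\begin{equation}\label{eq:fits}
\mathbb P\bigl(B(x,r)\text{ fits some }Q\in\D\bigr)\ge\tfrac12.
\end{equation}

When working in one cube $Q$ we normalize $\ell(Q)=1$ by the rescaling $f\mapsto\ell(Q)^{d-2}f(\ell(Q)\,\cdot)$, which preserves the numbers $m_P$. Suppose then that $B(x,r)$ is balanced and fits $Q$. We have $\frac1{8d}\le r\le\frac12$, so $y\mapsto(r^2-|y-x|^2)_+$ is $1$-Lipschitz. Since $\mu_Q$ has one sign and each $\nu_P$ has mean zero, \eqref{eq:decomposition} gives
\begin{equation}\label{eq:small}
\int(r^2-|y-x|^2)_+|\mu_Q(y)|\dd y\le\sqrt d\,\varepsilon_Q,\qquad\varepsilon_Q:=\sum_{P\subset Q}\ell(P)m_P.
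\end{equation}

\section{Proof of the Main Results}

Let $E\subset\R^d$ be a Borel set and $r:E\to[a,b]$ a Borel function such that $B(x,r(x))$ is balanced for all $x\in E$. We first prove the following two bounds and then deduce the theorems.

\begin{proposition}\label{prop:T}
We have $\int_ET(x,r(x))\dd x\lesssim\|\Delta f\|_{L^1}$.
\end{proposition}

\begin{proposition}\label{prop:W}
We have $\int_E|W(x,r(x))|\dd x\lesssim\|D^2f\|_{L^1}$.
\end{proposition}

Let $E_Q$ be the set of $x\in E$ for which $B(x,r(x))$ fits $Q$. By \eqref{eq:fits}, every Borel function $g\ge0$ that does not depend on $\omega$ satisfies
\begin{equation}\label{eq:average}
\int_Eg\le2\,\E\int_{\bigcup_QE_Q}g.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:T}}

We begin with the part of one sign. Inequality \eqref{eq:small} allows $\mu_Q$ to have large mass near the boundary of the ball. The next lemma shows that, on average in $x$, this mass is concentrated around one point $w$. Moreover, $w$ can be taken near the origin when the boundary passes near the origin.

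\begin{lemma}\label{lem:convex}
Let $Q$ be a closed axis-parallel unit cube containing $0$, let $\mu\ge0$ be a bounded measurable function vanishing outside $Q$, and let $\eta>0$. There is a function $F\ge0$ with $\int_QF\lesssim\eta$ such that the following holds for almost every $x\in Q$. Whenever $\int(r^2-|y-x|^2)_+\mu(y)\dd y\le\eta$, there is a point $w\in Q$ with
\begin{equation}\label{eq:convex}
\int_{B(x,r)}|y-w|^2\mu(y)\dd y+\frac{\eta|w|^2}{|t|^{1/4}}\le F(x),\qquad t:=r^2-|x|^2.
\end{equation}
If $t=0$ then $w=0$, and the second term is read as $0$.
\end{lemma}

\begin{proof}
If $\mu=0$ almost everywhere, take $w=0$. Otherwise consider
\[
J(x,t):=\int(t+2x\cdot y-|y|^2)_+\,\mu(y)\dd y,\qquad(x,t)\in\R^d\times\R,
\]
so that the hypothesis on $r$ reads $J(x,t)\le\eta$. The function $J$ is convex, and it is $C^1$ because spheres are null sets. For fixed $x$ it increases from $0$ to $\infty$, with $\partial_tJ>0$ wherever $J>0$. Hence $J(x,\tau(x))=\eta$ defines a $C^1$ function $\tau$. It is concave, because $\{t\le\tau(x)\}=\{J\le\eta\}$ is a convex set. Let
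\[
B_x:=\{y:\tau(x)+2x\cdot y-|y|^2>0\}
\]
and let $\bar y(x)\in Q$ be the barycenter of $\mu\chi_{B_x}$. Implicit differentiation gives $\nabla\tau=-2\bar y$, so $|\nabla\tau|\le2\sqrt d$. Put $\kappa=\min\{|\tau|,\frac12\}$. We now construct three functions $F_1,F_2,F_3$, each with integral $\lesssim\eta$ over $Q$.

First, the $C^1$ vector field
\[
X(x):=\int y\,(\tau(x)+2x\cdot y-|y|^2)_+\,\mu(y)\dd y
\]
satisfies $|X|\le\sqrt d\,\eta$ and
\[
F_1(x):=\int_{B_x}|y-\bar y(x)|^2\mu(y)\dd y=\int_{B_x}y\cdot(y-\bar y(x))\mu(y)\dd y=\tfrac12\operatorname{div}X(x).
\]
Thus $\int_QF_1\lesssim\eta$ by the divergence theorem.

Second, let $F_2:=\eta\kappa^{-1/2}|\nabla\tau|^2$ where $\tau\ne0$, and $F_2:=0$ elsewhere. A segment in $Q$ parallel to the $i$th axis splits into at most two parts on which $\tau$ is monotone. On each part the range of $\tau$ has length at most $2\sqrt d$. The substitution $s=\tau$ therefore gives $\int_{\tau\ne0}\kappa^{-1/2}|\partial_i\tau|\dd x_i\lesssim1$ along the segment. Hence $\int_QF_2\lesssim\eta$.

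Third, on the convex set $\Omega=Q\cap\{\tau>0\}$ let
\[
B'_x:=\{y:\kappa(x)^2+2x\cdot y-|y|^2>0\},\qquad F_3(x):=\int_{B'_x}|y|^2\mu(y)\dd y,
\]
and let $F_3:=0$ elsewhere. On $\Omega$ we have $\tau-\kappa^2\ge\kappa/2$. It follows that $\int_{B'_x}\mu\le2\eta/\kappa$, and that the Lipschitz function $Y(x):=J(x,\kappa(x)^2)$ takes values in $[0,\eta]$ on $\Omega$. Almost everywhere on $\Omega$,
\[
F_3(x)\le\int_{B'_x}(2x\cdot y+\kappa^2)\mu(y)\dd y
=x\cdot\nabla Y+(\kappa^2-2\kappa\,x\cdot\nabla\kappa)\int_{B'_x}\mu
\le x\cdot\nabla Y+C\eta.
\]
A line parallel to the $i$th axis meets $\Omega$ in an interval, and integration by parts on this interval gives $|\int x_i\,\partial_iY\dd x_i|\le3\eta$. Hence $\int_QF_3\lesssim\eta$.

Let $F=F_1+F_2+F_3$, and discard the null set where $\tau=0$ and $\nabla\tau\ne0$. Suppose that $t\le\tau(x)$.

If $|t|\ge\kappa^2$, take $w=\bar y(x)$. Since $B(x,r)\subset B_x$, the first term in \eqref{eq:convex} is at most $F_1(x)$. The second is at most $F_2(x)$; note that $w=0$ if $\kappa=0$.

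If $|t|<\kappa^2$, then $\tau(x)>0$, since otherwise $|t|\ge|\tau(x)|\ge\kappa^2$. Moreover $B(x,r)\subset B'_x$. Taking $w=0$, the left side of \eqref{eq:convex} is at most $F_3(x)$.
\end{proof}

We turn to the pieces of mean zero. Their cancellation is lost only when the boundary of the ball cuts them. Say that a sphere \emph{meets} $P$ if it intersects $\overline P$, and define
\[
Z_R(x,r):=\sum_{\substack{P\subset R\\ \{|y-x|=r\}\text{ meets }P}}m_P,\qquad h_R(x):=\max_{r\ge0}Z_R(x,r).
\]
The function $h_R$ is upper semicontinuous. For $P\subsetneq R$, let $R'$ be the child of $R$ containing $P$ and put $\delta(P,R):=\ell(P)/\dist(c_P,\partial R')$. Set
\[
\alpha_R:=m_R+\sum_{P\subsetneq R}\delta(P,R)^{1/4}m_P.
\]
Let $p>1$ be the exponent dual to $p'=4(d+1)$. Starting from the leaves, where $G_R=0$, define
\[
G_R:=\Bigl(\sum_{R'\in\ch(R)}H_{R'}^p\Bigr)^{1/p},\qquad H_R:=G_R+C_0\alpha_R.
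\]

\begin{lemma}\label{lem:spheres}
If $C_0\ge1$ is a large enough dimensional constant, then for all $R\subset Q$ in $\D$,
\[
\Bigl(\fint_Qh_R^2\Bigr)^{1/2}\le H_R.
\]
\end{lemma}

\begin{proof}
Fix $Q$, normalize $\ell(Q)=1$, and use induction on the size of $R$. For a leaf, $h_R=m_R\le H_R$.

Let $R$ have children. For $P,P'\subsetneq R$ write $P'\sim P$ if the two cubes have equal size and lie in different children of $R$. Let $V(P,P')$ be the set of $x\in Q$ for which some sphere centered at $x$ meets both. Such an $x$ satisfies $\bigl||x-c_P|^2-|x-c_{P'}|^2\bigr|\le2d\,\ell(P)$. This confines $x$ to a slab, so
\begin{equation}\label{eq:slab}
|V(P,P')|\lesssim\frac{\ell(P)}{|c_P-c_{P'}|}.
\end{equation}

We have $Z_R\le m_R+\sum_{R'\in\ch(R)}Z_{R'}$. Expand the square of the last sum. A cross term involves two cubes in different children of $R$. Call the larger one $P$; the other then lies in a unique $P'\sim P$. Thus, for every $r$,
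\[
\Bigl(\sum_{R'\in\ch(R)}Z_{R'}(x,r)\Bigr)^2
\le\sum_{R'\in\ch(R)}h_{R'}(x)^2+2\sum_{P\subsetneq R}m_P\sum_{P'\sim P}\chi_{V(P,P')}(x)h_{P'}(x).
\]
We integrate the right side over $Q$. By induction, and since $p\le2$, the first sum contributes at most $G_R^2$. By the Cauchy-Schwarz inequality, \eqref{eq:slab}, induction and H\"older's inequality,
\begin{align*}
\sum_{P'\sim P}\int_{V(P,P')}h_{P'}
&\lesssim\sum_{P'\sim P}\Bigl(\frac{\ell(P)}{|c_P-c_{P'}|}\Bigr)^{1/2}H_{P'}\\
&\le\Bigl(\sum_{P'\sim P}\Bigl(\frac{\ell(P)}{|c_P-c_{P'}|}\Bigr)^{2(d+1)}\Bigr)^{1/p'}\Bigl(\sum_{P'\sim P}H_{P'}^p\Bigr)^{1/p}
\lesssim\delta(P,R)^{1/4}G_R.
\end{align*}
For the first factor we used $\ell(P)/|c_P-c_{P'}|\le\delta(P,R)$ and $\sum_{k\in\mathbb Z^d\setminus\{0\}}|k|^{-d-1}<\infty$. For the second we used that the value of $H^p$ on any cube is at least the sum of its values on the children. Therefore, with $C$ independent of $C_0$,
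\[
\|h_R\|_{L^2(Q)}\le m_R+(G_R^2+C\alpha_RG_R)^{1/2}\le G_R+(1+C/2)\alpha_R.
\]
Take $C_0=1+C/2$.
\end{proof}

The sum of all the $H_R$ has no bound that is uniform in the number of generations. Because $p>1$, it has one after we remove one child of each cube. For each $R$ that is not a leaf, choose a child $R^*$ with the largest value of $H$, breaking ties by a fixed rule. Call the other children \emph{light}. Put
\[
s_R:=\sum_{R'\in\ch(R)\text{ light}}H_{R'},\qquad
\eta_Q:=\sum_{R\subset Q}\Bigl(\frac{\ell(R)}{\ell(Q)}\Bigr)^{1/8}(m_R+s_R).
\]

\begin{lemma}\label{lem:packing}
We have $\E\sum_Q\eta_Q\lesssim\|\nu\|_{L^1}$.
\end{lemma}

\begin{proof}
From $G_R^p\le H_{R^*}^p+H_{R^*}^{p-1}s_R$ and Bernoulli's inequality we get $G_R\le H_{R^*}+s_R/p$. Hence
\[
\frac{s_R}{p'}\le\sum_{R'\in\ch(R)}H_{R'}-H_R+C_0\alpha_R,
\]
and for a leaf both sides vanish. The $H$ terms telescope over the finite tree below each cube of side $L$, so $\sum_Rs_R\le p'C_0\sum_R\alpha_R$. Summing a geometric series, we find $\sum_Q\eta_Q\lesssim\sum_R\alpha_R$.

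Fix $1\le i\le j\le n$. For $P$ of generation $j$, let $P^{(i)}$ be its ancestor of generation $j-i$. Translating $\omega$ by a uniformly chosen element of $2^{-j}L\mathbb Z^d/L\mathbb Z^d$ preserves its distribution. It also preserves the cubes $P$ of generation $j$ and their numbers $m_P$. It makes the position of $P$ inside $P^{(i-1)}$ uniform, so the average of $\delta(P,P^{(i)})^{1/4}$ over these translations is at most
\[
\frac{2d}{2^{i-1}}\sum_{0\le k<2^{i-1}}(k+\tfrac12)^{-1/4}\lesssim2^{-i/4}.
\]
Summing over $i$ and $j$ gives $\E\sum_R\alpha_R\lesssim\E\sum_Pm_P\le3\|\nu\|_{L^1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:T}]
By \eqref{eq:average} and Lemma~\ref{lem:packing}, it suffices to prove
\begin{equation}\label{eq:local}
\int_{E_Q}T(x,r(x))\dd x\lesssim\eta_Q.
\end{equation}
Both sides are invariant under our rescaling, so let $\ell(Q)=1$. Put $R_0=Q$ and $R_{i+1}=R_i^*$ until a leaf is reached. Translate so that the center of this leaf is the origin.

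We say that $P\subset Q$ has \emph{class} $i$ if $P=R_i$ or $P$ lies in a light child of $R_i$. Each $P\subset Q$ has exactly one class. For any sphere centered at $x$, the sum of $m_P$ over the cubes of class $i$ that it meets is at most
\[
k_i(x):=m_{R_i}+\sum_{R'\in\ch(R_i)\text{ light}}h_{R'}(x).
\]
Let $\Lambda:=\sum_i2^{-i/8}k_i$. By Lemma~\ref{lem:spheres},
\begin{equation}\label{eq:Lambda}
\|\Lambda\|_{L^2(Q)}\le\sum_i2^{-i/8}(m_{R_i}+s_{R_i})\le\eta_Q.
\end{equation}

Fix $\eta>\sqrt d\,\eta_Q$ and apply Lemma~\ref{lem:convex} on $\overline Q$ with $\mu=|\mu_Q|$. Let $x\in E_Q$ lie outside the exceptional null set, and write $r=r(x)$, $B=B(x,r)$ and $t=r^2-|x|^2$. Since $\varepsilon_Q\le\eta_Q$, inequality \eqref{eq:small} shows that the lemma provides a point $w$ satisfying \eqref{eq:convex}. Taking $e=(w-x)/r$ and using \eqref{eq:decomposition},
\[
T(x,r)\lesssim\Bigl|\int_B(y-w)^{\otimes2}\nu(y)\dd y\Bigr|
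\le F(x)+\sum_{P\subset Q}\Bigl|\int_B(y-w)^{\otimes2}\nu_P(y)\dd y\Bigr|.
\]

If $\partial B$ does not meet $P$, then $P$ is disjoint from $B$ or contained in it. As $\nu_P$ has mean zero, its term is $\lesssim\ell(P)m_P$. These terms sum to $\lesssim\eta$.

Suppose that $\partial B$ meets a cube $P$ of class $i$. All $y\in\overline P$ satisfy $|y|\le\sqrt d\,2^{-i}$, and one of them satisfies $t=|y|^2-2x\cdot y$. Thus $|t|\lesssim2^{-i}$, and
\[
\sup_{y\in P}|y-w|^2\lesssim4^{-i}+|w|^2\lesssim2^{-i/8}\bigl(1+|w|^2|t|^{-1/8}\bigr),
\]
with the convention of Lemma~\ref{lem:convex} if $t=0$. Up to a constant, the cubes met by $\partial B$ therefore contribute at most
\[
\Lambda(x)\bigl(1+|w|^2|t|^{-1/8}\bigr)
\le\Lambda(x)+|w|^2\Bigl(\frac{\Lambda(x)^2}\eta+\frac\eta{|t|^{1/4}}\Bigr)
\le\Lambda(x)+\frac{d\Lambda(x)^2}\eta+F(x).
\]

Altogether $T(x,r(x))\lesssim\eta+F(x)+\Lambda(x)+\Lambda(x)^2/\eta$. By Lemma~\ref{lem:convex} and \eqref{eq:Lambda}, the integral of the right side over $Q$ is $\lesssim\eta$. Letting $\eta\downarrow\sqrt d\,\eta_Q$ proves \eqref{eq:local}.
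\end{proof}

\subsection{Proof of Proposition~\ref{prop:W}}

We use two classical facts. First, the matrix $\mathcal Rg:=D^2(\Gamma*g)$ of second order Riesz transforms is of weak type $(1,1)$, and away from the origin the gradient of its kernel is $O(|y|^{-d-1})$; see \cite[Chapters II and III]{St}. For $d=1$ it is the identity. Second, if $v$ is harmonic in a ball with center $x$, then $|v(x)|^{1/2}$ is at most a dimensional constant times the average of $|v|^{1/2}$ over that ball \cite[Section 9, Lemma 2]{FS}.

Define the Marcinkiewicz function
\[
N(y):=\sum_{P\in\D}\frac{m_P\,\ell(P)}{(\ell(P)+|y-c_P|)^{d+1}}.
\]
By Lemma~\ref{lem:decomposition} we have $\|N\|_{L^1}\lesssim\|\nu\|_{L^1}$. The next lemma is a stopping time argument of the kind used for Lenglart's martingale inequality.

\begin{lemma}\label{lem:riesz}
For $Q\in\D$ and $\beta:=\sum_{P\subset Q}\nu_P$ we have $\int_Q|\mathcal R\beta|^{1/2}\lesssim\int_QN^{1/2}$.
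\end{lemma}

\begin{proof}
Let $N_0=\sum_{P\subset Q}m_P\chi_P/|P|$, so that $N_0\lesssim N$. Given $\lambda>0$, call $P\subset Q$ good if $\sum_{P\subset R\subset Q}m_R/|R|\le\lambda$, and bad otherwise. Split $\beta=\beta_{\rm good}+\beta_{\rm bad}$ accordingly. Considering the smallest good cube that contains a given point, we see that
\[
\|\beta_{\rm good}\|_{L^1}\le\int_Q\sum_{P\text{ good}}\frac{m_P\chi_P}{|P|}\le\int_Q\min\{N_0,\lambda\}.
\]
Every bad cube lies in $\{N_0>\lambda\}$. Passing to the maximal ones, we see that the union of the concentric doubles of the bad cubes has measure at most $2^d|\{N_0>\lambda\}|$. Outside this union we have $|\mathcal R\beta_{\rm bad}|\lesssim N$, because each $\nu_P$ has mean zero. With the weak type bound for $\beta_{\rm good}$, this gives
\[
\bigl|\{y\in Q:|\mathcal R\beta(y)|>C\lambda\}\bigr|\lesssim\frac1\lambda\int_Q\min\{N,\lambda\}.
\]
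Multiply by $\lambda^{-1/2}$ and integrate, using $\int_0^\infty\lambda^{-3/2}\min\{N,\lambda\}\dd\lambda=4N^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
We claim that if $B(x,r)$ is balanced and fits $Q$, then
\begin{equation}\label{eq:pointwise}
|W(x,r)|^{1/2}\lesssim\fint_Q\bigl(|D^2f|+N\bigr)^{1/2}.
\end{equation}
The right side is $\lesssim M\bigl((|D^2f|+N)^{1/2}\bigr)(x)$. Since $M$ is bounded on $L^2$, the claim gives
\[
\int_{\bigcup_QE_Q}|W(x,r(x))|\dd x\lesssim\|D^2f\|_{L^1}+\|N\|_{L^1}\lesssim\|D^2f\|_{L^1},
\]
and the proposition follows from \eqref{eq:average}.

To prove \eqref{eq:pointwise}, normalize $\ell(Q)=1$. Then $r\sim1$ and $\varepsilon_Q\lesssim\inf_QN$. A Lipschitz function $\psi$ vanishing outside $B(x,r)$ satisfies $|\psi(y)|\lesssim\operatorname{Lip}(\psi)(r^2-|y-x|^2)_+$. So \eqref{eq:decomposition} and \eqref{eq:small} give
\begin{equation}\label{eq:lipschitz}
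\Bigl|\int\psi\nu\Bigr|\lesssim\operatorname{Lip}(\psi)\,\varepsilon_Q,\qquad
\|\mu'\|_{L^1}\lesssim\varepsilon_Q,\quad\text{where }\mu':=\mu_Q\chi_{B(x,r/2)}.
\end{equation}

Let $\Psi=K_1-K_\varphi$. This radial $C^{1,1}$ function vanishes outside $\B$, its restriction to $\overline\B$ is smooth, and $\Delta\Psi=\chi_\B/|\B|-\varphi$. Its gradient vanishes on $\partial\B$, so its Hessian at $z\in\partial\B$, taken from inside, is $z^{\otimes2}/|\B|$. Integration by parts gives
\[
\int\Delta\Psi(z)\,D^2f(x+rz)\dd z=\int D^2\Psi(z)\,\nu(x+rz)\dd z,
\]
and therefore
\[
W(x,r)-\varphi_r*D^2f(x)=\int_\B\Bigl(D^2\Psi(z)-\frac{z^{\otimes2}}{|\B|}\Bigr)\nu(x+rz)\dd z.
\]
The kernel on the right, extended by zero, is Lipschitz. By \eqref{eq:lipschitz} the difference is $O(\varepsilon_Q)$.

With $\beta$ as in Lemma~\ref{lem:riesz}, the function $v:=f-\Gamma*(\mu'+\beta)$ is harmonic in $B(x,r/2)$. By the mean value property,
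\[
\varphi_r*D^2f(x)=D^2v(x)+(\mathcal R\varphi_r)*(\mu'+\beta)(x).
\]
The function $\mathcal R\varphi_r$ and its gradient are bounded by a dimensional constant. By \eqref{eq:lipschitz} and $\int\nu_P=0$, the last term is $O(\varepsilon_Q)$. Thus $|W(x,r)|\lesssim|D^2v(x)|+\varepsilon_Q$.

Finally, the entries of $D^2v$ are harmonic in $B(x,r/2)$, so
\[
|D^2v(x)|^{1/2}\lesssim\int_{B(x,r/2)}|D^2v|^{1/2}
\le\int_Q\bigl(|D^2f|^{1/2}+|\mathcal R\mu'|^{1/2}+|\mathcal R\beta|^{1/2}\bigr).
\]
The weak type bound and Kolmogorov's inequality give $\int_Q|\mathcal R\mu'|^{1/2}\lesssim\|\mu'\|_{L^1}^{1/2}\lesssim\varepsilon_Q^{1/2}$. Lemma~\ref{lem:riesz} bounds the last term. Since $\varepsilon_Q\lesssim\inf_QN$, this proves \eqref{eq:pointwise}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:truncated}}\label{sec:final}

\begin{proof}
We may assume $\|\Delta f\|<\infty$. Mollifying $f$ increases neither $\|\Delta f\|$ nor $\|D^2f\|$, and the truncated maximal functions of the mollifications converge locally uniformly to $\M_{a,b}f$. Total variation is lower semicontinuous under convergence of distributions. So we may also assume that $f$ is smooth.

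Let $u=\M_{a,b}f$. On any ball the functions $A_rf$ with $a\le r\le b$ have uniformly bounded Hessians, so $u+c|x|^2$ is convex there for some $c$. Consequently $D^2u$ is a locally finite measure with positive semidefinite singular part. Let $\nabla^2u$ be the density of its absolutely continuous part. By Alexandrov's theorem, at almost every $x$ the function $u$ has a second order Taylor expansion with Hessian $\nabla^2u(x)$; see \cite[Sections 6.3 and 6.4]{EG}. At such a point, $\nabla^2u(x)$ dominates the Hessian of every smooth function that touches $u$ from below at $x$.

Let $r(x)$ be the smallest radius in $[a,b]$ at which the maximum is attained. This function is lower semicontinuous, hence Borel. Let $E=\{x:a<r(x)<b\}$. For almost every $x\notin E$ we have $\nabla^2u(x)\ge A_aD^2f(x)$ or $\nabla^2u(x)\ge A_bD^2f(x)$.

For $x\in E$, Lemma~\ref{lem:test} applies with $r=r(x)$. The ball $B(x,r(x))$ is thus balanced, and each function in that lemma touches $u$ from below near $x$. So for almost every $x\in E$ we have $\nabla^2u\ge T_e+W$ for all $e\in\R^d$, where $T_e$ and $W$ are evaluated at $(x,r(x))$. Since $\tr W=0$ on $E$, we obtain the inequalities of measures
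\begin{align*}
\Delta u&\ge-\bigl(A_a|\Delta f|+A_b|\Delta f|+\sqrt d\,\chi_ET\bigr),\\
D^2u&\ge-\bigl(A_a|D^2f|+A_b|D^2f|+\chi_E(T+|W|)\bigr)I.
\end{align*}
By Propositions~\ref{prop:T} and~\ref{prop:W}, the two brackets have integrals $\lesssim\|\Delta f\|$ and $\lesssim\|D^2f\|$ respectively. By Lemma~\ref{lem:basic}(i),
\[
\int u\,\Delta\zeta_L=\int(u-f)\Delta\zeta_L+\int\zeta_L\,\Delta f\longrightarrow\int\Delta f\qquad(L\to\infty).
\]
Lemma~\ref{lem:onesided} with $\gamma=\|\Delta f\|$ now gives both bounds.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:hessian} and~\ref{thm:laplacian}}

\begin{proof}
If $\M f\not\equiv\infty$, then $\M f\in L^1_\loc$ by Lemma~\ref{lem:basic}(ii). The functions $\M_{1/j,j}f$ increase to $\M f$ and are bounded below by $A_1f$, so they converge in $L^1_\loc$. Theorem~\ref{thm:truncated} and lower semicontinuity give both theorems for $u=\M f$. For $u=Mf$, apply this result to $|f|$ and use Lemma~\ref{lem:basic}(iii).
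\end{proof}

\begin{thebibliography}{LMPW26}

\bibitem[AP07]{AP} J. M. Aldaz and J. P\'erez L\'azaro, \emph{Functions of bounded variation, the derivative of the one dimensional maximal function, and applications to inequalities}, Trans. Amer. Math. Soc. 359 (2007), 2443--2461.

\bibitem[CCM11]{CCM} F. Chazal, D. Cohen-Steiner and Q. M\'erigot, \emph{Geometric inference for probability measures}, Found. Comput. Math. 11 (2011), 733--751.

\bibitem[EG92]{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.

\bibitem[FS72]{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. 129 (1972), 137--193.

\bibitem[HO04]{HO} P. Haj\l asz and J. Onninen, \emph{On boundedness of maximal functions in Sobolev spaces}, Ann. Acad. Sci. Fenn. Math. 29 (2004), 167--176.

\bibitem[Kin97]{Ki} J. Kinnunen, \emph{The Hardy-Littlewood maximal function of a Sobolev function}, Israel J. Math. 100 (1997), 117--124.

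\bibitem[Kur15]{Ku} O. Kurka, \emph{On the variation of the Hardy-Littlewood maximal function}, Ann. Acad. Sci. Fenn. Math. 40 (2015), 109--133.

\bibitem[LMPW26]{LMPW} S.-Y. Liao, J. Madrid, E. Palsson and J. Weigt, \emph{Sharp higher order regularity of discrete maximal functions}, arXiv:2607.10753, 2026.

\bibitem[Lon26]{Lo} Z. Long, \emph{Endpoint gradient bounds for centered convex maximal operators and probability kernels}, arXiv:2610.35760, 2026.

\bibitem[NTV03]{NTV} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. 190 (2003), 151--239.

\bibitem[Ope26]{OA} OpenAI, \emph{An endpoint gradient bound for the centered disk maximal operator}, preprint, github.com/openai/math, 2026.

\bibitem[ST83]{ST} D. D. Sleator and R. E. Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. 26 (1983), 362--391.

\bibitem[Ste70]{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

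\bibitem[Tan02]{Ta} H. Tanaka, \emph{A remark on the derivative of the one-dimensional Hardy-Littlewood maximal function}, Bull. Austral. Math. Soc. 65 (2002), 253--258.

\bibitem[Tem25]{Te} F. Temur, \emph{The second derivative of the discrete Hardy-Littlewood maximal function}, Istanb. J. Math. 3 (2025), 45--47.

\bibitem[Wei24]{W} J. Weigt, \emph{Sobolev bounds and counterexamples for the second derivative of the maximal function in one dimension}, arXiv:2409.12631, 2024.

\end{thebibliography}

\end{document}
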